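# Automatic continuity without ample generics: stationary independence and three questions of Sabok

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the automorphism group of every countable homogeneous structure with a stationary, not necessarily symmetric, independence relation has automatic continuity and the small index property. No extension property for partial automorphisms is assumed. This settles both problems for the random tournament. We prove the same for the automorphism groups of the Gurarij space, the Poulsen simplex, the hyperfinite II₁ factor and the Cuntz algebra $\mathcal O_2$. This answers all three of Sabok's questions on automatic continuity.

## 1. Introduction

Consider the following properties of a Polish group $G$.

- **(S)** *Steinhaus property.* There is $c$ such that $W^c$ is a neighbourhood of $1$ whenever $W=W^{-1}$ and countably many left translates of $W$ cover $G$.
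- **(I)** *Small index property.* Every subgroup of index less than $2^{\aleph_0}$ is open.
- **(C)** $G$ is not the union of a countable increasing chain of non-open subgroups.

Property (S) implies *automatic continuity*: every homomorphism from $G$ to a separable topological group is continuous [RS].

### Previous results

Groups with ample generics have all three properties [HHLS, KR]. Ample generics are usually obtained from the extension property for partial automorphisms (EPPA). The group $\mathrm{Aut}(\mathbb Q,<)$ lacks ample generics, but has all three properties by arguments that use elements of small support [Tr, RS, DH].

Neither method has worked for the random poset or the random tournament, which are singled out in [KP] as the two outstanding classical cases. The tournament problem also appears in Lascar's survey [La]. A 2026 preprint of Lupini proves (I) for the random poset. I know that preprint only through its citation in [P].

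For metric structures, automatic continuity is known for the measure algebra [BBM], Hilbert space [Ts] and the Urysohn space [Sa]. Malicki [Ma], building on Sabok [Sa], gave a general criterion for (S), (I) and (C); see also [RSu]. These criteria require exact homogeneity and a form of EPPA.

Sabok [Sa, Questions 11.1–11.3] asked whether automatic continuity holds for the automorphism groups of $\mathcal O_2$, the hyperfinite II₁ factor $R$, and the Gurarij space. For the last of these, the approach through ample generics of the rational Gurarij space is known to fail [KM].

### New results

Stationary independence relations were introduced by Tent and Ziegler [TZ]. Li [Li] dropped the symmetry axiom, obtaining *stationary weak independence relations* (SWIRs). The axioms are recalled in Section 3.

**Theorem A.** *Let $M$ be a countable ultrahomogeneous structure with a SWIR, possibly defined only over nonempty bases. Then $\mathrm{Aut}(M)$ has (S), (I) and (C). If $M$ is $\omega$-categorical, then $\mathrm{Aut}(M)$ also has the Bergman property.*

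The Bergman property says that if $W_1\subseteq W_2\subseteq\cdots$ exhaust $G$, then $G=W_n^n$ for some $n$.

The following structures have such a relation [KSW, §2]:

- the random tournament and the generic oriented graphs omitting an $n$-anticlique;
- the random poset, $(\mathbb Q,<)$, and all relational free amalgamation limits;
- free superpositions of these, such as the generic permutation and the ordered random graph.

**Theorem B.** *The following groups have (S), (I) and (C):*

1. *the linear isometry group of the real Gurarij space;*
2. *the affine homeomorphism group of the Poulsen simplex;*
3. *$\mathrm{Aut}(R)$;*
4. *$\mathrm{Aut}(\mathcal O_2)$.*

The method is to factor sequences converging to $1$ through boundedly many homomorphic images of a group already known to have these properties. In Theorem A, that group is always $\mathrm{Aut}(\mathbb Q,<)$.

The use of products of conjugates is inspired by [TZ]. Lemma 4 is a variant of the Ehrenfeucht–Mostowski and Katětov constructions. Section 4 develops Malicki's idea of combining stabilizers of nearby tuples.

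## 2. Factoring null sequences

A *null sequence* is a sequence converging to $1$. Put $L=\mathrm{Aut}(\mathbb Q,<)$.

**Definition.** A Polish group $G$ is *dominated* by a Polish group $H$ if there is $k$ such that every null sequence in $G$ has a subsequence of the form
$$\big(\rho_1(t_{1,r})\cdots\rho_k(t_{k,r})\big)_r ,$$
where the $\rho_i:H\to G$ are continuous homomorphisms and each $(t_{i,r})_r$ is null in $H$. The $\rho_i$ may depend on the sequence.

**Lemma 1.** *If $G$ is dominated by $H$, each of (S), (I), (C) passes from $H$ to $G$. A closed oligomorphic group dominated by $L$ has the Bergman property.*

*Proof.* (S) Let $W\subseteq G$ be as in (S), and let $c$ be a Steinhaus exponent of $H$. For any homomorphism $\rho:H\to G$, the set $\rho^{-1}(W^2)$ is symmetric. Countably many of its translates cover $H$, because $\rho(h)\in gW$ implies $gW\subseteq\rho(h)W^2$. Hence $\rho(t_r)\in W^{2c}$ eventually, for every null sequence $(t_r)$. So no null sequence avoids $W^{2ck}$, and this set is a neighbourhood of $1$.

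(I) If $K\le G$ has index less than $2^{\aleph_0}$, then each $\rho_i^{-1}(K)$ is open. So no null sequence avoids $K$.

(C) Suppose non-open subgroups $K_1\le K_2\le\cdots$ exhaust $G$. Choose a null sequence with $\alpha_n\notin K_n$, and factor a subsequence. For some $l$, all $\rho_i^{-1}(K_l)$ are open. The subsequence then lies eventually in $K_l$, a contradiction.

Finally, let $1\in W_1\subseteq W_2\subseteq\cdots$ exhaust $G$. Since $L$ has the Bergman property [DH], any set $\rho_1(L)\cdots\rho_k(L)$ lies in $W_n^n$ for large $n$. Arguing as for (C), some $W_n^n$ contains an open subgroup $V$. Oligomorphy gives $G=VFV$ with $F$ finite, and the result follows. ∎

The next lemma produces the factorizations. Given maps $\varphi_n:Y\to G$ and a finite set $J\subseteq\mathbb N$, write $\Phi_J=(\varphi_n)_{n\in J}:Y\to G^{|J|}$.

**Lemma 2.** *Let $Y$ be a nonempty Polish space, $G$ a Polish group, and $\varphi_n:Y\to G$ continuous maps. Assume:*

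$(*)$ *For every nonempty open $O\subseteq Y$ and finite $J$, there are $j>\max J$, a nonempty open $U\subseteq G^{|J|}$, and an open neighbourhood $N$ of $1$ such that $U\times N\subseteq\overline{\Phi_{J\cup\{j\}}(O)}$.*

*Then every null sequence $(\alpha_n)$ has a subsequence of the form $\varphi_{j_r}(y)^{-1}\varphi_{j'_r}(y')$, with $y,y'\in Y$ and $(j_r),(j'_r)$ strictly increasing.*

*Proof.* Fix a complete metric on $Y$. Let $Z_J(O)$ be the interior of $\overline{\Phi_J(O)}$.

We first make an observation. Let $U_0\subseteq Z_J(O)$ be nonempty and open. Choose a nonempty open $\tilde O\subseteq\Phi_J^{-1}(U_0)$, of diameter as small as desired, with closure inside $O$. Apply $(*)$ to $\tilde O$. The resulting $U$ lies in $\overline{U_0}$, so we may replace it by $U\cap U_0$. We obtain
$$\emptyset\ne U\subseteq U_0,\qquad U\times N\subseteq Z_{J\cup\{j\}}(\tilde O).$$

We now construct open sets $O_r,O'_r$, index sets $J_r,J'_r$ of size $r$, and tuples $a_r=(\alpha_{n_1},\dots,\alpha_{n_r})$ such that
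$$U_0:=Z_{J_r}(O_r)\cap Z_{J'_r}(O'_r)\,a_r^{-1}\ne\emptyset .$$
Start with $O_0=O_0'=Y$. At stage $r$, apply the observation to $(O_r,J_r,U_0)$, obtaining $O_{r+1},J_{r+1},U,N$. Then apply it to $(O'_r,J'_r,Ua_r)$, obtaining $O'_{r+1},J'_{r+1},U',N'$. Take both diameters below $2^{-r}$. Choose $n_{r+1}>n_r$ with $\alpha_{n_{r+1}}\in N'$. For any $u'\in U'$, the point $(u'a_r^{-1},1)$ witnesses the condition at stage $r+1$.

The sets $O_r$ and $O'_r$ shrink to points $y$ and $y'$. For $l\ge r$, projecting to the first $r$ coordinates shows that $\overline{\Phi_{J_r}(O_l)}\,a_r$ meets $\overline{\Phi_{J'_r}(O'_l)}$. By continuity, $\Phi_{J_r}(y)a_r=\Phi_{J'_r}(y')$. ∎

## 3. Stationary independence

Let $M$ be a countable set and $G\le\mathrm{Sym}(M)$ a closed subgroup. Subsets and tuples of $M$ in this section are finite, and juxtaposition of sets denotes union. We write $G_C$ for the pointwise stabilizer of $C$, and $a\equiv_C b$ if $b\in G_Ca$.

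We assume that a relation $A\perp_C B$ satisfies the following axioms, and that so does its *opposite* $B\perp_C A$.

- **(Inv)** If $A\perp_C B$ and $g\in G$, then $gA\perp_{gC}gB$.
- **(Ex)** For all $A,B,C$ there is $g\in G_C$ with $gA\perp_C B$.
- **(Sta)** If $a\equiv_C a'$, $a\perp_C B$ and $a'\perp_C B$, then $a\equiv_{BC}a'$.
- **(Mon)** If $A\perp_C B$, $A'\subseteq A$ and $B'\subseteq B$, then $A'\perp_C B'$.
- **(Tr)** If $C\subseteq D$, $A\perp_C D$ and $A\perp_D B$, then $A\perp_C B$.

Every SWIR has these properties [KSW, §2.1]. We use (Inv) and (Mon) without comment.

**Theorem 3.** *Under these assumptions, $G$ is dominated by $\mathrm{Aut}(\mathbb Q,<)$, with $k=12$.*

Theorem A follows from Theorem 3, Lemma 1 and the known properties of $L$. If the relation is defined only over nonempty bases, fix $c\in M$ and apply Theorem 3 to the open subgroup $G_c$, adding $c$ to every base. This suffices because every null sequence is eventually in $G_c$.

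### 3.1. An action of $L$

Define $t_n\in L$ by $t_n(x)=x$ for $x\le n$, and $t_n(x)=x+n(x-n)$ for $x\ge n$. Then $t_n\to1$. Also $x<t_1x<\dots<t_mx$ whenever $x>2m$.

**Lemma 4.** *There is a continuous homomorphism $\rho:L\to G$ such that the elements $\tau_n=\rho(t_n)$ have the following property. For every $m$, set $D$ and tuple $d$, there is $d'\equiv_D d$ with*
$$\tau_nd'\ \perp_{\tau_nD}\ D\cup d'\cup\tau_1d'\cup\dots\cup\tau_{n-1}d'\qquad(1\le n\le m).\tag{1}$$

*Proof.* Give $M$ one relation for each $G$-orbit of tuples. Then $M$ is ultrahomogeneous with automorphism group $G$.

Call $N$ an *$L$-structure* if it is a countable structure whose finite substructures embed in $M$, equipped with an action of $L$ by automorphisms with open point stabilizers. Types over finite sets and the relation $\perp$ make sense in $N$, by embedding finite subsets in $M$. There are countably many types over each finite set.

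Let $N$ be an $L$-structure, $p$ a type over a finite set $D\subseteq N$, and $m\in\mathbb N$. Choose a tuple $\bar x$ of rationals whose stabilizer fixes $D$ pointwise and whose first entry exceeds $2m$. Order $I=L\bar x$ lexicographically. For $i=\ell\bar x$, put $D_i=\ell D$ and $p_i=\ell p$. These do not depend on the choice of $\ell$.

We adjoin tuples $d_i$ realizing $p_i$, for $i\in I$, so that $d_i\perp_{D_i}B$ for every finite $B\subseteq N\cup\bigcup_{j<i}d_j$. To do this, take a finite $J\subseteq I$ and a finite $F\subseteq N$ containing $D_i$ for all $i\in J$. Embed $F$ in $M$, and choose the $d_i$, $i\in J$, in increasing order using (Ex). By (Sta), the type of $(F,(d_i)_{i\in J})$ is uniquely determined. These types are therefore compatible as $F$ and $J$ grow. They define an extension $N'$ of $N$, after identifying entries declared equal.

The group $L$ preserves the order on $I$. By the same uniqueness, $\ell d_i=d_{\ell i}$ extends the action to an action on $N'$ by automorphisms. Point stabilizers are open. Since $\bar x<t_1\bar x<\dots<t_m\bar x$, the tuple $d'=d_{\bar x}$ satisfies (1).

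Start from the empty structure and iterate $\omega$ times, treating every triple $(D,p,m)$ that arises. The union realizes all types over its finite subsets, so it is isomorphic to $M$. Its $L$-action is the required $\rho$. ∎

### 3.2. Free sequences

Call a sequence $(f_n)$ in $G$ *free* if the following holds. Suppose we are given $m$, a set $C$, and, for $n\le m$, sets $C_n$ and tuples $b_n,c_n$ with
$$C_n\cup f_nC_n\subseteq C,\qquad f_nb_n\equiv_{f_nC_n}c_n,\qquad b_n\perp_{C_n}C,\qquad c_n\perp_{f_nC_n}C.\tag{2}$$
Then there is a single $u\in G_C$ with $uf_nu^{-1}b_n=c_n$ for all $n\le m$.

Freeness is invariant under simultaneous conjugation.

**Lemma 5.** *For comeagre many $h\in G$, the sequence $f_n=\tau_n^{-1}h\tau_nh^{-1}$ is free.*

*Proof.* Fix the data $m,C,C_n,b_n,c_n$; there are countably many choices. The truth of (2) is locally constant in $h$, and the conclusion is an open condition. So it suffices to show that if $h$ satisfies (2), then every neighbourhood $G_Dh$ contains an element satisfying the conclusion.

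Put $\sigma_n=h\tau_nh^{-1}$ and $Z_n=\sigma_nC_n=\tau_nf_nC_n$. Enlarge $D$ to contain $C$ and all $Z_n$. Let $d=(b_1,c_1,\dots,b_m,c_m)$. Moving $d$ by an element of $G_C$ affects neither (2) nor the conclusion, so we may assume $d\perp_C D$. By (Tr),
$$b_n\perp_{C_n}D,\qquad c_n\perp_{f_nC_n}D.\tag{3}$$

The property in Lemma 4 also holds for the conjugate sequence $(\sigma_n)$. Choose $d'=(b'_n,c'_n)_n\equiv_D d$ satisfying (1) for $(\sigma_n)$. Choose $d''=(b''_n,c''_n)_n\equiv_D d$ satisfying (1) for $(\tau_n)$. Set $e'_n=\sigma_nb'_n$ and $e''_n=\tau_nc''_n$.

By (3), $e'_n\perp_{Z_n}\sigma_nD$ and $e''_n\perp_{Z_n}\tau_nD$. So (1) and (Tr) give
$$e'_n\perp_{Z_n}D\,d'\,e'_1\cdots e'_{n-1},\qquad e''_n\perp_{Z_n}D\,d''\,e''_1\cdots e''_{n-1}.$$
Moreover,
$$e'_n\equiv_{Z_n}\sigma_nb_n=\tau_nf_nb_n\equiv_{Z_n}\tau_nc_n\equiv_{Z_n}e''_n .$$
By (Sta) and induction on $n$, some $v\in G_D$ maps $(d',e'_1,\dots,e'_m)$ to $(d'',e''_1,\dots,e''_m)$. Then
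$$\tau_n^{-1}v\sigma_nv^{-1}b''_n=\tau_n^{-1}ve'_n=c''_n .$$
Since $d''\equiv_C d$, the element $vh$ satisfies the conclusion. ∎

**Lemma 6.** *Let $(f_n)$ be free, and let $P\subseteq E_n\subseteq C$ for $n\le m$. There are sets $A_n$ and bijections $\psi_n:A_n\to E_n$ with the following property. For every set $B$ there is $w\in G_P$ such that, for all $n\le m$, the map $F_n=wf_nw^{-1}$ extends $\psi_n$ and satisfies $C\perp_{E_n}F_nB$.*

*Proof.* Put $P_n=f_n^{-1}P$ and $Q=P\cup P_1\cup\dots\cup P_m$. Conjugating $(f_n)$ by $g\in G_P$ replaces $Q$ by $gQ$. So we may assume $C\perp_P Q$.

By (Ex), choose $s_n\in G$ agreeing with $f_n^{-1}$ on $P$, such that $A_n:=s_nE_n$ satisfies $A_n\perp_{P_n}Q$. Put $S=C\cup Q\cup A_1\cup\dots\cup A_m$. After multiplying $s_n$ on the left by an element of $G_{A_n}$, we may also assume
$$X_n:=s_nC\ \perp_{A_n}S .\tag{4}$$
By (Tr) for the opposite relation, $X_n\perp_{P_n}Q$.

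Let $c$ enumerate $C$. Since $f_ns_n\in G_P$, condition (2) holds with $(Q,P_n,s_nc,c)$ in place of $(C,C_n,b_n,c_n)$. So there is $u\in G_Q$ such that $f'_n=uf_nu^{-1}$ maps $s_nc$ to $c$ for every $n\le m$. In particular, $f'_nX_n=C$ and $f'_nA_n=E_n$. Let $\psi_n=f'_n|_{A_n}$.

Given $B$, choose $v\in G_S$ with $X_1\cdots X_m\perp_S v^{-1}B$. By (4) and (Tr), $X_n\perp_{A_n}v^{-1}B$. Applying $vf'_n$ gives $C\perp_{E_n}vf'_nv^{-1}B$. Since $v$ fixes $A_n\cup E_n$ pointwise, $vf'_nv^{-1}$ extends $\psi_n$. Take $w=vu$. ∎

### 3.3. Proof of Theorem 3

Use Lemmas 4 and 5 to choose a sequence $(f_n)$ that is free for $\perp$, and a sequence $(g_n)$ that is free for the opposite relation. On $Y=G^3$ define
$$\varphi_n(x,y,z)=(zf_nz^{-1})^{-1}\,(yg_ny^{-1})\,(xf_nx^{-1}).$$
For fixed $(x,y,z)$, this is a product of six terms $\rho_i(t_n^{\pm1})$, with $\rho_i:L\to G$ continuous homomorphisms. By Lemma 2, it remains to verify $(*)$.

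Let $O\supseteq G_Px\times G_Py\times G_Pz$, and let $J$ be finite. Write
$$f^1_n=xf_nx^{-1},\qquad f^2_n=yg_ny^{-1},\qquad f^3_n=zf_nz^{-1}.$$
These sequences are null, so we can choose $m>\max J$ such that $f^1_m,f^2_m,f^3_m\in G_P$. For $n\le m$ put
$$E_n=P\cup(f_n^2)^{-1}P,\qquad E'_n=f^2_nE_n,\qquad C=\bigcup_{n\le m}(E_n\cup E'_n).$$

Apply Lemma 6 to $(f^1_n)$ and the sets $E_n$, obtaining $\psi_n:A_n\to E_n$. Apply it to $(f^3_n)$ and the sets $E'_n$, obtaining $\psi'_n:A'_n\to E'_n$. The sets
$$U_n=\{\alpha\in G:\ \alpha|_{A_n}=(\psi'_n)^{-1}f^2_n\psi_n\}$$
are open and nonempty. By the choice of $m$, both $\psi_m$ and $\psi'_m$ are the identity of $P$, so $U_m=G_P$.

We claim that $U_1\times\dots\times U_m\subseteq\overline{\Phi_{\{1,\dots,m\}}(O)}$. This gives $(*)$ with $j=m$.

Let $\alpha_n\in U_n$ for $n\le m$, and let $b$ be any tuple. Lemma 6 provides simultaneous $G_P$-conjugates $(F_n)$ of $(f^1_n)$ and $(F'_n)$ of $(f^3_n)$, extending $\psi_n$ and $\psi_n'$, such that
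$$C\perp_{E_n}b_n,\qquad C\perp_{E'_n}c_n,\qquad\text{where } b_n=F_nb,\quad c_n=F'_n\alpha_nb .$$
The element $F'_n\alpha_nF_n^{-1}$ maps $b_n$ to $c_n$ and agrees with $f^2_n$ on $E_n$. Hence $f^2_nb_n\equiv_{E'_n}c_n$.

Since $(f^2_n)$ is free for the opposite relation, some $u\in G_C\subseteq G_P$ satisfies $uf^2_nu^{-1}b_n=c_n$ for all $n\le m$. Therefore
$$(F'_n)^{-1}(uf^2_nu^{-1})F_n\,b=\alpha_nb\qquad(n\le m).$$
As $b$ was arbitrary, the claim follows. ∎

## 4. Passing to completions

Let $\Gamma\le\mathrm{Sym}(M)$ be closed, with $M$ countable, and let $\Gamma_0\le\Gamma$ be dense. Let $\Gamma\to G$ be a continuous homomorphism with dense image in a Polish group $G$. We suppress it from the notation. Write $x^s=s^{-1}xs$.

**Proposition 7.** *Suppose there is $k$ with the following property.*

**(H)** *Let $V$ be a neighbourhood of $1$ in $G$, let $B\subseteq M$ be finite, and let $s_{i,n}\in\Gamma_0$ for $1\le i\le k$ and $1\le n\le m$. Then the closure of*
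$$\bigcup_{\substack{x_1,\dots,x_k\in V\\ x_1\cdots x_k=1}}\ \prod_{n\le m}\Big(\Gamma_B\,x_1^{s_{1,n}}\,\Gamma_B\cdots\Gamma_B\,x_k^{s_{k,n}}\,\Gamma_B\Big)\ \subseteq G^m$$
*is a neighbourhood of the identity. Here $\prod$ denotes the Cartesian product.*

*Then every null sequence in $G$ has a subsequence whose $r$-th term is a product of $2k+2$ factors $h_i\gamma_{i,r}h_i^{-1}$, with $h_i\in G$ fixed and $(\gamma_{i,r})_r$ null in $\Gamma$. In particular, $G$ is dominated by $\Gamma$.*

*Proof.* Let $\Gamma_{(n)}$ be the pointwise stabilizer of the first $n$ points of $M$. On $Y=G^{k+1}\times\prod_n\Gamma_{(n)}^{k+1}$ define
$$\varphi_n\big((h_i),(\gamma_{i,l})\big)=h_0\gamma_{0,n}h_0^{-1}\cdots h_k\gamma_{k,n}h_k^{-1}.$$
By Lemma 2, it suffices to verify $(*)$ for basic open sets $O$.

Choose $j>\max J$ such that $O$ places no restriction on the coordinates $\gamma_{i,j}$. Choose a point of $O$ with $h_i\in\Gamma_0$, with $\gamma_{i,n}\in\Gamma_0$ for $n\in J$, and with $\gamma_{i,j}=1$. For $n\in J\cup\{j\}$, put $g_{i,n}=h_i\gamma_{i,n}h_i^{-1}$.

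Since $O$ is open, there are a neighbourhood $V_0$ of $1$ and a finite set $B_0$ such that $\Phi_{J\cup\{j\}}(O)$ contains all tuples
$$\big(e_0g_{0,n}u_{0,n}e_0^{-1}\cdots e_kg_{k,n}u_{k,n}e_k^{-1}\big)_n,\qquad e_i\in V_0,\quad u_{i,n}\in\Gamma_{B_0}.$$

Choose $V$ with $V^k\subseteq V_0$. Given $x_i\in V$ with $x_1\cdots x_k=1$, take $e_i=x_1\cdots x_i$, so that $e_0=e_k=1$. Put $s_{i,n}=g_{i,n}\cdots g_{k,n}$. Omitting the index $n$, the $n$-th entry above equals
$$g_0u_0\,x_1g_1u_1\cdots x_kg_ku_k=s_0\cdot u_0^{s_1}x_1^{s_1}\,u_1^{s_2}x_2^{s_2}\cdots x_k^{s_k}\,u_k .$$

Apply (H) with $B=B_0\cup\bigcup_{i,n}s_{i,n}^{-1}B_0$. It gives an open neighbourhood $N$ of $1$ with $\prod_n s_{0,n}N\subseteq\overline{\Phi_{J\cup\{j\}}(O)}$. Since $s_{0,j}=1$, this is $(*)$. ∎

## 5. The Gurarij space and the Poulsen simplex

We treat both cases together. An *admissible polytope* is a nonempty polytope with rational vertices in some $\mathbb R^d$. In the Gurarij case we also require symmetry about $0$. Fibre products of admissible polytopes along surjective coordinate projections are admissible. Norms on tuples are maximum norms.

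### A countable model

For a tuple $a$ of real functions on a set $\Omega$, put $K(a)=\{a(\omega):\omega\in\Omega\}$.

By taking successive fibre products, build an inverse sequence of admissible polytopes with surjective coordinate projections. Let $\Omega\subseteq\mathbb R^{\mathbb N}$ be its limit, and $M$ the set of coordinate functions on $\Omega$. Every tuple $a$ from $M$ has admissible $K(a)$. By bookkeeping, we arrange:

**(E)** If an admissible $Z\subseteq\mathbb R^{d+l}$ projects onto $K(a)$, where $a\in M^d$, then $Z=K(a,b)$ for some $b\in M^l$.

Applying (E) to graphs of rational linear functions shows that $M$ is a $\mathbb Q$-vector space. Let $X$ be its closure in $C(\Omega)$.

In the symmetric case, (E) says that $M$ is the Fraïssé limit of the finite-dimensional rational polyhedral normed spaces. Its completion $X$ is the Gurarij space; see [GK, KM].

In the other case, $X$ is the space of continuous affine functions on $\Omega$. Every admissible polytope is a projection of an admissible simplex. By (E), $\Omega$ is thus an inverse limit of simplices, hence a Choquet simplex. For a rational point $x\in K(a)$, apply (E) to the cone with base $K(a)\times\{0\}$ and apex $(x,1)$. The apex lifts to an extreme point of $\Omega$. So the extreme points are dense, and $\Omega$ is the Poulsen simplex by its uniqueness [LOS].

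Let $G$ be the group in Theorem B(1) or B(2). It is the group of surjective linear isometries of $X$, required to be unital in the second case, with the topology of pointwise convergence.

Let $\Gamma$ be the group of permutations of $M$ that preserve $K(\cdot)$. It embeds continuously in $G$. By (E) and back-and-forth, tuples $a,b$ lie in the same $\Gamma$-orbit exactly when $K(a)=K(b)$.

Declare $a\perp_c b$ if $K(a,c,b)$ is the fibre product of $K(a,c)$ and $K(c,b)$ over $K(c)$. This relation is symmetric. Axiom (Ex) follows from (E), and the other axioms are immediate. By Theorem 3 and Lemma 1, $\Gamma$ has (S), (I) and (C).

The group $\Gamma$ is dense in $G$. Indeed, let $\alpha\in G$, let $a$ be a tuple from $M$, and let $\varepsilon>0$ be rational. Choose $b$ in $M$ with $\|b-\alpha a\|<\varepsilon$. Since $K(\alpha a)=K(a)$, the admissible polytope
$$\{(y,x)\in K(b)\times K(a):\|x-y\|\le\varepsilon\}$$
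projects onto both factors. By (E), it equals $K(b,\gamma a)$ for some $\gamma\in\Gamma$. Then $\|\gamma a-\alpha a\|<2\varepsilon$.

### Verification of (H), with $k=4$ and $\Gamma_0=\Gamma$

For admissible $K$ and rational $0<t<1$, put
$$T_t(K)=\{((1-t)z+tu,\ (1-t)z+tv):z,u,v\in K\}.$$
This is an admissible polytope, and a reflexive symmetric relation on $K$. The operation $T_t$ commutes with coordinate projections of $K$.

We need one further fact: there is $\delta>0$ such that
$$x,y\in K,\quad\|x-y\|<\delta\quad\Longrightarrow\quad(x,y)\in T_t(K).\tag{5}$$
To see this, triangulate $K$. The barycentric coordinates $\lambda(x)$ are uniformly continuous in $x$. So if $x$ and $y$ are close enough, there is a nonnegative vector $\mu\le\lambda(x),\lambda(y)$ of total mass $1-t$. Take $z,u,v$ to be the barycentres of the normalizations of $\mu$, $\lambda(x)-\mu$ and $\lambda(y)-\mu$.

Now let $V,B,s_{i,n}$ be given, and let $a$ enumerate $B$. Choose a tuple $f$ from $M$ containing all $s_{i,n}a$, and $\varepsilon>0$, such that $\|\alpha f-f\|<\varepsilon$ implies $\alpha^{\pm1}\in V$. By (E), there is $e\in\Gamma$ with $K(f,ef)=T_t(K(f))$. For small $t$ we have $e^{\pm1}\in V$. Take
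$$(x_1,x_2,x_3,x_4)=(e,e^{-1},e,e^{-1}).$$

Put $K=K(a)$ and $T=T_t(K)$. For $s=s_{i,n}$ we have $K(a,x_i^sa)=K(sa,e^{\pm1}sa)=T$. So every double coset $\Gamma_Bx_i^{s_{i,n}}\Gamma_B$ equals
$$\mathcal D=\{\gamma\in\Gamma:K(a,\gamma a)=T\}.$$
As $\Gamma$ is dense, it suffices to show that $\mathcal D^4$ contains every $\alpha\in\Gamma$ with $\|\alpha a-a\|<\delta$.

For such $\alpha$, (5) gives $S:=K(a,\alpha a)\subseteq T$. Consider the admissible polytope
$$Z=\{(z_0,\dots,z_4):(z_0,z_4)\in S,\ (z_{i-1},z_i)\in T\text{ for }1\le i\le4\}.$$
If $(x,y)\in S$, then $(x,y,y,y,y)\in Z$. So the outer pair of coordinates maps $Z$ onto $S$.

If $(x,y)\in T$, choose $x',x''$ with $(x,x')\in S$ and $(x'',x)\in S$. Then $(x,y,x,x',x')$ and $(x'',x'',x,y,x)$ lie in $Z$. Since $T$ is symmetric, each consecutive pair of coordinates maps $Z$ onto $T$.

By (E), $Z=K(\gamma_0a,\dots,\gamma_4a)$ for some $\gamma_i\in\Gamma$ with $\gamma_0=1$ and $\gamma_4=\alpha$. Each $\gamma_{i-1}^{-1}\gamma_i$ lies in $\mathcal D$, so $\alpha\in\mathcal D^4$.

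This proves (H). Proposition 7 and Lemma 1 give Theorem B(1) and B(2). ∎

## 6. The hyperfinite II₁ factor and the Cuntz algebra

Write $\mathcal A=R$ as the tracial infinite tensor power of $M_2(\mathbb C)$, or $\mathcal A=\mathcal O_2$ as the infinite tensor power of $\mathcal O_2$. Give $G=\mathrm{Aut}(\mathcal A)$ its usual topology: pointwise convergence in $\|\cdot\|_2$ for $R$, and in norm for $\mathcal O_2$.

We use the following standard facts. Inner automorphisms are dense in $\mathrm{Aut}(R)$ and in $\mathrm{Aut}(\mathcal O_2)$. All finite and countable tensor powers of $\mathcal O_2$ are isomorphic to $\mathcal O_2$. For $\mathcal O_2$, see [Rø, Chapter 5].

A *block* is the tensor product of finitely many of the factors. Two blocks are *disjoint* if they have no factor in common. A unitary is *local* if it lies in a block. The automorphisms $\mathrm{Ad}\,u$ with $u$ local are dense in $G$.

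For each block $F$, the flip of $F\otimes F$ is a pointwise norm limit of inner automorphisms. In the case of $R$ it is implemented by a self-adjoint unitary.

### 6.1. A dense subgroup with ample generics

Choose a countable group $\mathcal U$ of local unitaries that is invariant under finitary permutations of the factors and meets the unitary group of each block in a norm-dense set. Put $\Gamma_0=\mathrm{Ad}\,\mathcal U$. Let $\Lambda$ be the group generated by $\Gamma_0$ and the finitary permutations.

Let $M$ be the $\Lambda$-orbit of a finite generating set of the first factor. Let $\Gamma\le\hat\Gamma$ be the closures of $\Gamma_0\le\Lambda$ in $\mathrm{Sym}(M)$. Both embed continuously and densely in $G$. The pointwise stabilizers of blocks form a neighbourhood basis at $1$ in each of them.

**Lemma 8.** *The group $\hat\Gamma$ has ample generics.*

*Proof.* We use Rosendal's criterion [BMT, Proposition 3.2]. A topologically transitive continuous action of a Polish group on a Polish space has a comeagre orbit under the following condition. For every nonempty open $U$ and identity neighbourhood $V$, there is a nonempty open $U'\subseteq U$ such that $U_1\cap VU_2\neq\emptyset$ for all nonempty open $U_1,U_2\subseteq U'$.

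Consider the conjugation action on $\hat\Gamma^m$, and pick $(g_n)\in U\cap\Lambda^m$. Choose a block $F$ so large that the $g_n$ act only on $F$, that $\hat\Gamma_F\subseteq V$, and that
$$U'=\{(g'_n):g'_n|_F=g_n|_F\text{ for all }n\}\subseteq U.$$

Pick a tuple from $\Lambda^m$ in each of $U_1$ and $U_2$. An automorphism preserving $F$ preserves its relative commutant. So these tuples have the form $(g_n\otimes\beta^i_n\otimes\mathrm{id})_n$, $i=1,2$, where the $\beta_n^i$ act on a block $F_1$ disjoint from $F$. Enlarge $F_1$ so that agreement with the $i$-th tuple on $F\otimes F_1$ implies membership in $U_i$.

Let $\theta\in\hat\Gamma_F$ exchange $F_1$ with a new copy $F_2$. The tuple $(g_n\otimes\beta_n^1\otimes\beta_n^2\otimes\mathrm{id})_n$, acting on $F\otimes F_1\otimes F_2$, belongs to $\Lambda^m$. It lies in $U_1\cap\theta U_2\theta^{-1}$.

The same argument with $F=\mathbb C$ proves topological transitivity. ∎

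Thus $\hat\Gamma$ has (S), (I) and (C) by [KR]. We will verify (H) for $\Gamma_0\le\Gamma$ with $k=14$. Null sequences in $\Gamma$ are null in $\hat\Gamma$, so Proposition 7 will show that $G$ is dominated by $\hat\Gamma$. Lemma 1 then gives Theorem B(3) and B(4).

Fix $V$, $B$ and $s_{i,n}=\mathrm{Ad}\,w_{i,n}$. Choose a block $F$ containing $B$ and all $w_{i,n}$. Enlarging $F$ and shrinking $V$, assume that $V$ consists of the automorphisms moving each element of a finite set $\mathcal F\subseteq F$ by less than a fixed amount. In particular, $V=V^{-1}$.

Let $H$ be the group of unitaries lying in blocks disjoint from $F$. Then $\mathrm{Ad}\,H$ lies in the closure of $\Gamma_B$ in $G$. So it suffices to verify (H) with $\mathrm{Ad}\,H$ in place of $\Gamma_B$.

### 6.2. Unitaries close to $1$ in norm

**Lemma 9.** *There is $\delta>0$ with the following property. If $v_1,\dots,v_m$ are local unitaries with $\|v_n-1\|<\delta$, then $(\mathrm{Ad}\,v_n)_n$ is a limit of tuples from sets*
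$$\prod_{n\le m}\big(\mathrm{Ad}H\;x_1^{s_{1,n}}\,\mathrm{Ad}H\cdots x_{12}^{s_{12,n}}\,\mathrm{Ad}H\big),\qquad x_i\in V,\quad x_1\cdots x_{12}=1.$$

*Proof.* Let $r\in U(2)$ be a real rotation through an angle in $(0,\pi/2)$. Take the angle so small that $\mathrm{Ad}\,e\in V$ for every unitary $e\in\mathcal A$ with $\|e-1\|\le\|r-1\|$.

Put $P=\mathrm{diag}(0,1)$. The matrix $P$ and the conjugates of $rPr^*$ by $\mathrm{diag}(1,\zeta)$, for $\zeta=1,-1,i$, form a basis of the Hermitian $2\times2$ matrices. Apply the inverse function theorem to the product of the four corresponding one-parameter groups. It gives $\delta>0$ and an identity
$$\mathrm{diag}(\lambda,1)=d_0\,(rd_1r^*)\,d_2\,(rd_3r^*)\,d_4\,(rd_5r^*)\,d_6\qquad(|\lambda|=1,\ |\lambda-1|\le\delta),\tag{6}$$
where $d_j=\mathrm{diag}(1,z_j(\lambda))$ and the $z_j$ are continuous circle-valued functions.

Choose a block $E$ disjoint from $F$ with all $v_n\in F\otimes E$. In further disjoint blocks, choose a copy $\tilde F$ of $F$ and a unital copy $D$ of $M_2(\mathbb C)$. Matrix notation refers to $D$. Write $a\mapsto\tilde a$ for the automorphism exchanging $F$ and $\tilde F$.

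Choose unitaries $\sigma_l\in F\otimes\tilde F$ such that $\mathrm{Ad}\,\sigma_l$ converges pointwise in norm to the flip. We compute in $\ell^\infty(\mathcal A)/c_0(\mathcal A)$. There $\sigma=(\sigma_l)$ implements the flip exactly and commutes with $E$ and $D$. Put
$$W=\mathrm{diag}(1,\sigma),\qquad e=W^*rW,$$
and let $e_l$ be the unitary defined in the same way from $\sigma_l$.

Substitute $v=v_n$ for $\lambda$ in (6), and apply $W^*(\cdot)W$. The left side $\mathrm{diag}(v,1)$ is unchanged. On the right, $r$ becomes $e$, and $d_j$ becomes $\mathrm{diag}(1,z_j(\tilde v))\in H$. Hence $\mathrm{diag}(v,1)\in H(eHe^*H)^3$. The element $\mathrm{diag}(1,v)$ is conjugate to it by a unitary of $D$. Multiplying the two gives
$$v\in H(eHe^*H)^6 .\tag{7}$$

For a unitary $w\in F$, the element $w\tilde w$ commutes with $\sigma$, and hence with $e$. Therefore
$$w^*ew=\tilde w\,e\,\tilde w^*\in HeH.\tag{8}$$
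So (7) remains true when the $i$-th occurrence of $e^{\pm1}$ is replaced by $w_{i,n}^*e^{\pm1}w_{i,n}$.

Now take $x_i=\mathrm{Ad}\,e_l$ for odd $i$ and $x_i=\mathrm{Ad}\,e_l^*$ for even $i$. These lie in $V$, since $\|e_l-1\|=\|r-1\|$. Letting $l\to\infty$ proves the lemma. ∎

### 6.3. Reduction to Lemma 9

**Lemma 10.** *There is an open neighbourhood $N$ of $1$ in $G$ with the following property. If $u_1,\dots,u_m$ are local unitaries with $\mathrm{Ad}\,u_n\in N$, then there are $y\in V$ and local unitaries $v_n$ with $\|v_n-1\|<\delta$ such that*
$$\mathrm{Ad}\,u_n\in\mathrm{Ad}\,v_n\cdot\mathrm{Ad}H\;y^{s_{13,n}}\,\mathrm{Ad}H\,(y^{-1})^{s_{14,n}}\,\mathrm{Ad}H\qquad(n\le m).$$

*Proof.* Given the $u_n$, choose $E$ and $\tilde F$ as in Lemma 9, with all $u_n\in F\otimes E$. The neighbourhood $N$ will not depend on these choices.

*The case $\mathcal O_2$.* Fix in advance a unitary $\sigma\in F\otimes F$ that approximately implements the flip, and regard it as an element of $F\otimes\tilde F$. Define the automorphism $y(a)=\sigma\tilde a\sigma^*$. If the approximation is good enough, then $y\in V$ and $\|y(w_{i,n})-w_{i,n}\|<\delta/3$ for all $i,n$.

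Approximate $\sigma$ by a finite sum of elementary tensors. This gives $N$ such that $\|\sigma u\sigma^*-u\|<\delta/3$ whenever the unitary $u$ commutes with $\tilde F$ and $\mathrm{Ad}\,u\in N$.

We have $\tilde u_n\in H$. With $w=w_{13,n}$ and $w'=w_{14,n}$,
$$y^{s_{13,n}}\circ\mathrm{Ad}\,\tilde u_n\circ(y^{-1})^{s_{14,n}}=\mathrm{Ad}\,u'_n,\qquad u'_n=w^*y(w)\cdot\sigma u_n\sigma^*\cdot y(w')^*w' .$$
Thus $\|u'_n-u_n\|<\delta$. Take $v_n=u_n(u'_n)^*$.

*The case $R$.* Here $F\cong M_d(\mathbb C)$. For $\eta>0$, let $N$ consist of the automorphisms that move every unitary of $F$ by less than $\eta$ in $\|\cdot\|_2$. This set is open, since $U(F)$ is compact.

Average $wu_nw^*$ over $w\in U(F)$. This gives a contraction $a_n\in E$ with $\|u_n-a_n\|_2\le\eta$. Write $a_n=h_n|a_n|$ with $h_n\in U(E)\subseteq H$. Since
$$\|1-|a_n|\|_2\le\|1-a_n^*a_n\|_2\le2\eta,$$
we have $\|u_nh_n^*-1\|_2\le3\eta$.

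Let $q_n$ be the spectral projection of $u_nh_n^*$ for $\{\lambda:|\lambda-1|\ge\delta\}$. Then $\mathrm{tr}(q_n)\le9\eta^2/\delta^2$. By functional calculus,
$$u_n=v_nv'_nh_n,$$
where $v_n,v'_n\in U(F\otimes E)$, $\|v_n-1\|<\delta$, and $v'_n-1$ is supported on $q_n$.

The algebra $F$ is spanned by $d^2$ tensor products of Pauli matrices, which form a group modulo scalars. Let $p$ be the join of all conjugates of $q_1,\dots,q_m$ by these unitaries. Then $p$ commutes with $F$, so $p\in E$. Also $\mathrm{tr}(p)\le9md^2\eta^2/\delta^2$.

Let $\sigma\in F\otimes\tilde F$ be the self-adjoint flip unitary. Put $e=p\sigma+1-p$ and $y=\mathrm{Ad}\,e=y^{-1}$. Since $\|e-1\|_2\le2\,\mathrm{tr}(p)^{1/2}$, we have $y\in V$ if $\eta$ was chosen small enough.

Finally, $v'_n=e\,\tilde v'_n\,e$ with $\tilde v'_n\in H$. Identity (8) holds for this $e$ too, so $\mathrm{Ad}\,u_n$ has the required form. ∎

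Take $x_{13}=y$ and $x_{14}=y^{-1}$, and use Lemma 9 for $x_1,\dots,x_{12}$. Then the closure in (H) contains every tuple $(\mathrm{Ad}\,u_n)_n\in N^m$ with the $u_n$ local. Such tuples are dense in $N^m$. This proves (H) and completes the proof of Theorem B. ∎
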